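\documentclass[a4paper]{amsart}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\dif}{\mathrm{d}}
\newcommand*{\up}{\uparrow}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\forr}{forr}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\Set\{\}

\begin{document}
\title{Multiparty quantum advantage over quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every fixed $k$ we construct a $k$-player number-on-the-forehead problem on $n$-bit inputs that can be solved with $O(\log n)$ qubits of communication, while every interactive randomized protocol needs $\Omega((n/\log n)^{1/(k+4)})$ bits.
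The same method gives an explicit function whose randomized complexity is bounded by an absolute constant and whose nondeterministic complexity is $\Omega(n/2^{k})$.
\end{abstract}
\maketitle

\section{Notation and background}
This article compares quantum and classical communication in the number-on-the-forehead model of Chandra, Furst, and Lipton \cite{CFL}.
We first fix the terminology and review what is known.
Finite sets carry the uniform probability measure, logarithms are binary, and all implied constants are absolute.

Let $k\geq 2$ and let $X=X_{1}\times\dotsb\times X_{k}$ be a finite set.
Given an input $x\in X$, player $i$ sees every coordinate except $x_{i}$.
A \emph{deterministic protocol} of cost $t$ is a binary tree of depth at most $t$.
At each internal node a designated player announces a bit that depends only on the coordinates visible to that player, and this bit selects the next node.
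The leaves are labeled by $0$ or $1$, and $\Pi(x)$ denotes the output of the protocol $\Pi$.
A \emph{cylinder} is a subset of $X$ whose indicator function is independent of one of the coordinates, and a \emph{cylinder intersection} is an intersection of cylinders.

Let $F$ be a Boolean function on $X$, possibly partial.
Its \emph{randomized complexity} $R(F)$ is the least $t$ such that some probability distribution on protocols of cost $t$ errs with probability at most $1/3$ at every point of the domain of $F$.
Its \emph{quantum complexity} $Q(F)$ is defined likewise, but the players exchange qubits, see \cite{LSS}.
In our quantum protocols only two players communicate, and they share no prior entanglement.
If $F$ is total, its \emph{nondeterministic complexity} $N(F)$ is the logarithm of the least number of cylinder intersections with union $F^{-1}(1)$.
This is a lower bound for the cost of deterministic protocols.
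We call a family of functions \emph{explicit} if it can be evaluated in polynomial time.

Raz \cite{Raz} proved that for two players $R(F)$ can be exponentially larger than $Q(F)$.
It has been a long-standing problem whether this remains true for every number of players, cf.\ \cite{GP,LSS}.
The separations in \cite{GP,YZ} concern only classical protocols without interaction.
A companion problem, due to Beame, David, Pitassi, and Woelfel \cite{BDPW}, asks for an explicit function with small $R(F)$ and large $N(F)$.
The table lists lower bounds for explicit functions of $n$-bit inputs; see also the comments after Theorem~\ref{thm:nondet}.
\begin{center}
\begin{tabular}{lccc}
\toprule
 & $k=2$ & $k=3$ & $k\geq 4$ \\
\midrule
$R$, when $Q=O(\log n)$ & $n^{\Omega(1)}$ \cite{Raz} & --- & --- \\
$N$, when $R=O(1)$ & $n$ (equality) & $n^{1/3}$ \cite{KLM}, $n^{1/2}$ \cite{KL} & $\log n$ \cite{BDPW} \\
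\bottomrule
\end{tabular}
\end{center}

For an even integer $p\geq 2$, the \emph{box norm with side $p$} of $h:X\to\R$ is given by
\[
\norm{h}_{\square(p)}^{p^{k}}
:=
\int \prod_{\omega\in[p]^{k}} h(x^{\omega}) \,\dif (x_{i,j})_{i\in[k],j\in[p]},
\qquad
x^{\omega}:=(x_{1,\omega_{1}},\dotsc,x_{k,\omega_{k}}),
\]
where $[p]=\Set{1,\dotsc,p}$ and $x_{i,j}\in X_{i}$.
For any $i\in[k]$ we can integrate out the variables $x_{i,j}$ first and obtain
\begin{equation}
\label{eq:power}
\norm{h}_{\square(p)}^{p^{k}}
=
\int \Big( \int_{X_{i}} \prod_{\eta\in[p]^{[k]\setminus\Set{i}}} h(y,x^{\eta}) \,\dif y \Big)^{p},
\end{equation}
with $y$ placed in the $i$-th slot.
The standard lower bound technique rests on the case $p=2$ of the following inequality.
\begin{theorem}[{\cite{BNS,CT}}]
\label{thm:BNS}
If $C\subset X$ is a cylinder intersection, then $\abs{\int 1_{C}h}\leq\norm{h}_{\square(p)}$.
\end{theorem}
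We include the proof because Proposition~\ref{prop:absorb} is a refinement of it.
\begin{proof}
Multiplying $h$ by an indicator function that is independent of $x_{i}$ multiplies the non-negative outer integrand in \eqref{eq:power} by $0$ or $1$.
Hence $\norm{1_{C}h}_{\square(p)}\leq\norm{h}_{\square(p)}$.
By Jensen's inequality, the right-hand side of \eqref{eq:power} does not increase if the $p$-th power is taken outside the integral.
Doing this for each coordinate in turn gives $\abs{\int h}\leq\norm{h}_{\square(p)}$ for every $h$.
\end{proof}
Bounds on $R(F)$ are usually obtained by summing this inequality over the leaves of a protocol.
Such bounds extend to $Q(F)$ \cite{LSS}, so they cannot separate the two complexities.

\section{Main result}
A finite group is \emph{$D$-quasirandom} if its non-trivial irreducible representations have dimension at least $D$ \cite{Gow}.
Zorin-Kranich \cite{ZK} proved that a dense subset of a power of such a group contains corners of almost every side length.
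After a change of variables, his main estimate says that a cylinder intersection has nearly the same density in most fibers of the product map.
He controls the density by a box norm, using quasirandomness in one variable at a time, and he absorbs factors that omit a coordinate by induction.
We use quasirandomness in the same way, and our induction on communication protocols loosely resembles his absorption.
We use boxes with a long side, and this makes the bounds polynomial.

\begin{theorem}
\label{thm:quantum}
There is a constant $C$ such that for all $k\geq 2$ and $n\geq C^{k}$ there is an explicit partial function $F$ on $(\Set{0,1}^{n})^{k}$ with
\[
Q(F)=O(\log n)
\quad\text{and}\quad
R(F)=\Omega\big((n/\log n)^{1/(k+4)}\big).
\]
\end{theorem}
The gap is exponential for each fixed $k$, and it is superpolynomial as long as $k=o(\log n/\log\log n)$.

\begin{theorem}
\label{thm:nondet}
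There is a constant $C$ such that for all $k\geq 2$ and $n\geq C2^{k}$ there is an explicit total function $F$ on $(\Set{0,1}^{n})^{k}$ with
\[
R(F)\leq 385
\quad\text{and}\quad
N(F)=\Omega(n/2^{k}).
\]
\end{theorem}
For fixed $k$ this is optimal up to constant factors.
For growing $k$ it matches the best known lower bound for any explicit function.

We recall, but have not been able to check, three related announcements from 2026.
They concern a quantum advantage for three players with a small exponent, proved by a regularity argument in the style of \cite{KLM} (Wang, Wu, and Yang), an optimal two-player separation built from number fields (Goh and Hatami), and separations like Theorem~\ref{thm:nondet} for a fixed number of players.
We claim no priority for those cases.
We know of no earlier version of Theorem~\ref{thm:quantum} for $k\geq 4$, or of Theorem~\ref{thm:nondet} with a randomized cost independent of $k$.

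Both functions are lifts of two-player problems.
Call a map $\pi:G\to A$ \emph{balanced} if all its fibers have the same size.
The \emph{lift} of a function $\psi$ on $A^{2}$ is the function on $G^{k}$ given by
\[
\psi^{\up}(x_{1},\dotsc,x_{k})
:=
\psi\big(\pi(x_{1}x_{3}\dotsm x_{k}),\ \pi(x_{2}x_{3}\dotsm x_{k})\big).
\]
If $\pi$ is balanced, the pair of arguments on the right is uniformly distributed in $A^{2}$.
Player $2$ knows the first argument and player $1$ knows the second, so a protocol for $f$ gives a protocol for $f^{\up}$ of the same type and cost.
For an earlier use of products in quasirandom groups in this model, see \cite{GV}.
Our lower bounds come from the following estimate.

\begin{theorem}
\label{thm:lift}
Let $p\geq 2$ be even, let $G$ be a finite $D$-quasirandom group, and let $\pi:G\to A$ be balanced.
Let $\psi_{0},\psi_{1}:A^{2}\to[-B,B]$ have $\square(p)$ norm at most $\beta>0$, and suppose that
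\begin{equation}
\label{eq:D}
D^{1/2}\geq 2p^{k-1}\abs{A}^{p^{k-2}}(B/\beta)^{p^{k}}.
\end{equation}
Then for every deterministic protocol $\Pi$ on $G^{k}$ of cost $t\geq 0$, the function $h(x):=\psi_{\Pi(x)}^{\up}(x)$ satisfies
\[
\abs[\Big]{\int h}\leq\norm{h}_{\square(p)}\leq 2^{(t+1)/p}\beta.
\]
\end{theorem}
Thus a protocol much shorter than $p$ increases the norm only by a factor close to $1$.
The two-player problems are supplied by the next two propositions.

\begin{proposition}
\label{prop:forr}
Let $p\geq 32$ be a power of $2$.
There are a set $A=\Set{0,1}^{\ell}$ with $\ell=O(p^{6}\log p)$, an explicit partial function $f$ on $A^{2}$, and a probability density $\nu=\psi+\psi'$ on $A^{2}$ such that
\begin{enumerate}
\item\label{it:Q} $Q(f)=O(\log p)$,
\item\label{it:mass} $\int 1_{\Set{f=1}}\nu\geq 1/5$ and $\int 1_{\Set{f=0}}\geq 99/100$,
\item\label{it:low} $\norm{\psi}_{\square(p)}\leq 2^{1/p}$ and $\norm{\psi}_{\infty}\leq 2^{O(p\log p)}$,
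\item\label{it:high} $\norm{\psi'}_{\square(2)}\leq 2^{-p}$ and $\norm{\psi'}_{\infty}\leq 2^{\ell}$.
\end{enumerate}
\end{proposition}

\begin{proposition}
\label{prop:code}
Let $d\geq 8$ be a power of $8$ and let $A=\Set{0,1}^{192d}$.
There are an explicit total function $f$ on $A^{2}$ and a function $\chi:A^{2}\to\Set{\pm1}$ such that
\[
R(f)\leq 385,\qquad
\int f\geq 2^{-42d},\qquad
\norm{\chi}_{\square(2)}=2^{-48d},
\]
and $\chi=1$ on $f^{-1}(1)$.
\end{proposition}

In both deductions we take $G=SL_{2}(\F_{2^{s}})$, which is $2^{s-2}$-quasirandom by a classical theorem of Frobenius.
A matrix in $G$ is described by its first column, which is any non-zero vector, and by one free parameter $\theta\in\F_{2^{s}}$.
This parameter is the upper right entry if the upper left entry is non-zero, and the lower right entry otherwise.
So the elements of $G$ are encoded by $3s$ bits, and we decode the unused strings as the identity.
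For $\ell\leq s$, the first $\ell$ bits of $\theta$ define a balanced map $\pi:G\to\Set{0,1}^{\ell}$.
Lifts of explicit functions by this map are explicit.

\begin{proof}[Proof of Theorem~\ref{thm:quantum} assuming Theorem~\ref{thm:lift} and Proposition~\ref{prop:forr}]
Take the objects from Proposition~\ref{prop:forr} and put $F=f^{\up}$, so that $Q(F)=O(\log p)$.
We will apply Theorem~\ref{thm:lift} twice: to $(\psi_{0},\psi_{1})=(1,\psi)$ with side $p$ and $\beta=2^{1/p}$, and to $(\psi_{0},\psi_{1})=(0,\psi')$ with side $2$ and $\beta=2^{-p}$.
Both instances of \eqref{eq:D} hold for some
\[
s=O\big(k\log p+p^{k-2}\ell+p^{k+1}\log p+2^{k}(\ell+p)\big)=O(p^{k+4}\log p),
\]
and we may assume $s\geq\ell$.

Taking a majority of boundedly many repetitions, we get a randomized protocol for $F$ with cost $t=O(R(F))$ and error at most $1/100$.
By \eqref{it:mass} and averaging over its randomness, there is a deterministic protocol $\Pi$ of cost $t$ with
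\[
\int\Pi\,\nu^{\up}-\int\Pi\geq\frac{99}{100}\cdot\frac15-\frac{2}{100}>\frac16.
\]
On the other hand, Theorem~\ref{thm:lift} shows that the left-hand side equals
\[
\int\big(\Pi\,\psi^{\up}+(1-\Pi)\big)-1+\int\Pi\,(\psi')^{\up}
\leq 2^{(t+2)/p}-1+2^{(t+1)/2-p}.
\]
Since $p\geq 32$, this is less than $1/6$ if $t\leq p/10$.
Hence $R(F)=\Omega(p)$.
It remains to choose the largest $p$ for which $3s\leq n$ and to pad the inputs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondet} assuming Theorem~\ref{thm:lift} and Proposition~\ref{prop:code}]
Take the objects from Proposition~\ref{prop:code} and put $F=f^{\up}$, so that $R(F)\leq 385$.
With $p=2$, $B=1$, and $\beta=2^{-48d}$, the condition \eqref{eq:D} holds for some $s=O(2^{k}d)$ with $s\geq 192d$.
Theorem~\ref{thm:lift} with $t=0$ gives $\norm{\chi^{\up}}_{\square(2)}\leq 2^{1-48d}$.
By Theorem~\ref{thm:BNS}, a cylinder intersection $C\subset F^{-1}(1)$ has measure
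\[
\int 1_{C}=\int 1_{C}\chi^{\up}\leq 2^{1-48d}.
\]
Since $\int F\geq 2^{-42d}$, we obtain $N(F)\geq 6d-1$.
Choose the largest $d$ for which $3s\leq n$ and pad the inputs.
\end{proof}

\section{Tools}
The only property of quasirandom groups that we need is the case of the regular representation in \cite[Corollary 3]{Aus}, which is quoted as \cite[Lemma 3.1]{ZK}.
\begin{lemma}
\label{lem:mixing}
If $G$ is a finite $D$-quasirandom group and $u,v:G\to[-1,1]$, then
\[
\int_{G}\abs[\Big]{\int_{G}u(y)v(yg)\,\dif y-\int u\int v}\,\dif g\leq D^{-1/2}.
\]
\end{lemma}

Box norms with long sides are also called grid norms, see \cite{Hat,KLM} for the case of two variables.
They satisfy the following well-known inequality, which implies the triangle inequality by multilinearity.
\begin{lemma}
\label{lem:holder}
For even $p$ and any functions $h_{\omega}:X\to\R$ we have
\[
\abs[\Big]{\int\prod_{\omega\in[p]^{k}}h_{\omega}(x^{\omega})}\leq\prod_{\omega\in[p]^{k}}\norm{h_{\omega}}_{\square(p)}.
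\]
\end{lemma}
\begin{proof}
Fix $i$ and write $\omega=(j,\eta)$ with $j=\omega_{i}$.
The integral equals $\int\prod_{j}\Phi_{j}$, where $\Phi_{j}=\int\prod_{\eta}h_{(j,\eta)}(y,x^{\eta})\,\dif y$.
By H\"older's inequality its absolute value is at most $\prod_{j}(\int\Phi_{j}^{p})^{1/p}$.
Each $\int\Phi_{j}^{p}$ is an integral of the original form, in which the $i$-th index of the functions has been frozen at $j$.
Repeat this for every $i$.
\end{proof}

Finally, Proposition~\ref{prop:code} uses algebraic-geometric codes.
We write $v*v'$ for the coordinatewise product of two vectors.
\begin{lemma}[{\cite{GS,Shum}}]
\label{lem:code}
For every power $d\geq 8$ of $8$ one can construct in polynomial time a $d$-dimensional subspace $V\subset\F_{64}^{7d}$ with the following property.
Every non-zero vector in the span of $\Set{v*v':v,v'\in V}$ has at least $3d$ non-zero coordinates.
\end{lemma}
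Indeed, the tower in \cite{GS} contains a function field over $\F_{64}$ of genus at most $d$ with a rational place $P_{\infty}$ and $7d$ further rational places.
By the Riemann--Roch theorem, evaluating $\mathcal{L}(2dP_{\infty})$ at the latter places gives a code of dimension at least $d$, and we let $V$ be a subcode.
Sums of products lie in $\mathcal{L}(4dP_{\infty})$, whose non-zero elements have at most $4d$ zeros.
An algorithm that finds a basis is given in \cite{Shum}.

\section{Absorbing a protocol}
The proof of Theorem~\ref{thm:lift} has three steps:
\begin{enumerate}
\item Absorb the messages into the box norm, by induction on the protocol.
\item Show that products along a box are almost independent, using quasirandomness in one variable at a time.
\item Deduce that lifting almost preserves the box norm.
\end{enumerate}
The first step is the one that distinguishes classical from quantum protocols.

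\begin{proposition}
\label{prop:absorb}
Let $p$ be even, let $h_{0},h_{1}:X\to\R$, and let $\Pi$ be a deterministic protocol of cost $t$.
Then the function $h(x):=h_{\Pi(x)}(x)$ satisfies
\[
\norm{h}_{\square(p)}\leq 2^{t/p}\max\big(\norm{h_{0}}_{\square(p)},\norm{h_{1}}_{\square(p)}\big).
\]
\end{proposition}
\begin{proof}
We use induction on $t$.
If the tree is a single leaf, then $h$ is $h_{0}$ or $h_{1}$.
Otherwise, suppose that player $i$ speaks at the root and announces the bit $\phi(x)$, which is independent of $x_{i}$.
The two subtrees are protocols $\Pi_{0},\Pi_{1}$ of cost $t-1$, defined on all of $X$.
Put $g_{e}(x):=h_{\Pi_{e}(x)}(x)$ for $e\in\Set{0,1}$, so that $h(x)=g_{\phi(x)}(x)$.

In the inner integral of \eqref{eq:power}, the $p^{k-1}$ bits $\phi(x^{\eta})$ do not depend on $y$.
Since $p$ is even, we may replace the pattern formed by these bits by a sum over all patterns:
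\begin{align*}
\norm{h}_{\square(p)}^{p^{k}}
&=\int\Big(\int\prod_{\eta}g_{\phi(x^{\eta})}(y,x^{\eta})\,\dif y\Big)^{p}\\
&\leq\sum_{\sigma:[p]^{[k]\setminus\Set{i}}\to\Set{0,1}}\int\Big(\int\prod_{\eta}g_{\sigma(\eta)}(y,x^{\eta})\,\dif y\Big)^{p}.
\end{align*}
After expanding the $p$-th power, each summand is an integral as in Lemma~\ref{lem:holder}, so it is at most $\max_{e}\norm{g_{e}}_{\square(p)}^{p^{k}}$.
There are $2^{p^{k-1}}$ summands.
Taking roots gives
\[
\norm{h}_{\square(p)}\leq 2^{1/p}\max_{e}\norm{g_{e}}_{\square(p)},
\]
and the inductive hypothesis applies to $g_{0}$ and $g_{1}$.
\end{proof}

The second step follows the use of quasirandomness in \cite[Proposition 4.1]{ZK}.
\begin{lemma}
\label{lem:grid}
Let $G$ be a finite $D$-quasirandom group, let $q\geq 0$, and let $f_{\eta}:G\to[-1,1]$ for $\eta\in[p]^{q}$.
Write $w^{\eta}:=w_{1,\eta_{1}}\dotsm w_{q,\eta_{q}}$.
Then
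\[
\int\abs[\Big]{\int_{G}\prod_{\eta}f_{\eta}(yw^{\eta})\,\dif y-\prod_{\eta}\int f_{\eta}}\,\dif(w_{i,j})_{i\in[q],j\in[p]}
\leq(p^{q}-1)D^{-1/2}.
\]
\end{lemma}
\begin{proof}
We use induction on $q$.
For $q=0$ both sides vanish.
For $q\geq 1$ put
\[
F_{j}(y):=\prod_{\eta:\eta_{1}=j}f_{\eta}(yw_{2,\eta_{2}}\dotsm w_{q,\eta_{q}}),
\]
so that the inner integral is $\int\prod_{j}F_{j}(yw_{1,j})\,\dif y$.
The variable $w_{1,p}$ occurs only in the last factor.
By Lemma~\ref{lem:mixing} in this variable, that factor can be replaced by $\int F_{p}$ with an average error of at most $D^{-1/2}$.
After $p-1$ such replacements we arrive at $\prod_{j}\int F_{j}$.
By the inductive hypothesis, each $\int F_{j}$ can in turn be replaced by $\prod_{\eta:\eta_{1}=j}\int f_{\eta}$ with an average error of at most $(p^{q-1}-1)D^{-1/2}$.
All factors are bounded by $1$, so the errors add up, and $(p-1)+p(p^{q-1}-1)=p^{q}-1$.
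\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The first inequality is a case of Theorem~\ref{thm:BNS}.
By Proposition~\ref{prop:absorb}, it remains to show that
\[
\norm{\psi^{\up}}_{\square(p)}^{p^{k}}\leq 2\beta^{p^{k}}
\]
for $\psi\in\Set{\psi_{0},\psi_{1}}$.

Put $q=k-2$ and $w_{i,j}=x_{i+2,j}$.
For fixed $w=(w_{i,j})$, let $\lambda_{w}$ be the distribution of the array $(\pi(yw^{\eta}))_{\eta\in[p]^{q}}$, where $y$ is uniform in $G$.
Let $\lambda$ be the uniform distribution on all arrays with entries in $A$.
Apply Lemma~\ref{lem:grid} to indicator functions of fibers of $\pi$ and sum over the $\abs{A}^{p^{q}}$ arrays.
Since $\pi$ is balanced, this gives
\[
\int\norm{\lambda_{w}-\lambda}_{\ell^{1}}\,\dif w\leq p^{q}\abs{A}^{p^{q}}D^{-1/2}.
\]
The integrand in the definition of $\norm{\psi^{\up}}_{\square(p)}^{p^{k}}$ is
\[
\prod_{\eta\in[p]^{q}}\prod_{i,j\in[p]}\psi(a_{i,\eta},b_{j,\eta}),
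\qquad
a_{i,\eta}=\pi(x_{1,i}w^{\eta}),\quad b_{j,\eta}=\pi(x_{2,j}w^{\eta}).
\]
For fixed $w$, the $2p$ arrays $a_{i}$ and $b_{j}$ are independent samples from $\lambda_{w}$.
Replacing them by samples from $\lambda$ changes the expectation by at most $2pB^{p^{k}}\norm{\lambda_{w}-\lambda}_{\ell^{1}}$.
After this replacement the factors with different $\eta$ are independent, and each has expectation $\norm{\psi}_{\square(p)}^{p^{2}}$.
Therefore
\[
\norm{\psi^{\up}}_{\square(p)}^{p^{k}}
\leq\norm{\psi}_{\square(p)}^{p^{k}}+2p^{k-1}\abs{A}^{p^{k-2}}B^{p^{k}}D^{-1/2}
\leq 2\beta^{p^{k}}
\]
by \eqref{eq:D}.
\end{proof}

\section{The two-player problems}
The first problem is Aaronson's forrelation \cite{Aar,AA} composed with an inner product.
A similar two-player problem is studied in \cite{GRT}.
The use of correlated Gaussians follows \cite{Aar,RT}, and the treatment of high Fourier degrees is in the spirit of \cite{She}.

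\begin{proof}[Proof of Proposition~\ref{prop:forr}]
Put $M=4p^{6}$, $m=2M$, and $r=8\log m$.
Let $H$ be the orthogonal $M\times M$ Hadamard matrix, whose entries are $\pm M^{-1/2}$.
For $z=(u,v)\in\Set{\pm1}^{M}\times\Set{\pm1}^{M}$ let
\[
\forr(z):=M^{-1}\langle u,Hv\rangle\in[-1,1].
\]
Let $A=(\F_{2}^{r+1})^{m}$, so that $\ell=m(r+1)$.
For $a,b\in A$ define $z=z(a,b)\in\Set{\pm1}^{m}$ by
\[
z_{l}:=(-1)^{a_{l,0}+a_{l,1}b_{l,1}+\dotsb+a_{l,r}b_{l,r}}.
\]
If $(a,b)$ is uniform, then so is $z$.
Set $f(a,b)=1$ if $\forr(z)\geq 1/5$ and $f(a,b)=0$ if $\forr(z)\leq 1/10$.

\emph{The quantum protocol.}
We simulate a query to $z$ as in \cite{BCW}.
The player who knows $a$ sends the state $m^{-1/2}\sum_{l}\lvert l\rangle\lvert a_{l}\rangle$.
The other player multiplies the $l$-th term by $z_{l}$ and sends the state back.
After erasing $a_{l}$, the first player holds the unit vector $m^{-1/2}(u,v)$, maps it unitarily to $(2m)^{-1/2}(u+Hv,u-Hv)$, and measures.
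The outcome lies in the first half with probability $(1+\forr(z))/2$.
Boundedly many repetitions determine $f$ with error at most $1/3$, which proves \eqref{it:Q}.

\emph{The density.}
Let $\gamma$ be a standard Gaussian vector in $\R^{M}$, let $\xi=(\gamma,H^{T}\gamma)\in\R^{m}$, and put
\[
\nu:=\E\prod_{l\in[m]}(1+z_{l}\sin\xi_{l})=\sum_{S\subset[m]}c_{S}z_{S},
\qquad
c_{S}:=\E\prod_{l\in S}\sin\xi_{l},
\quad
z_{S}:=\prod_{l\in S}z_{l}.
\]
This is a probability density on $A^{2}$, and $\abs{c_{S}}\leq 1$.
Let $\abs{S}=j\geq 1$, and let $\sigma_{l}$, $l\in S$, be independent uniform signs.
From $\sin\xi_{l}=-i\,\E_{\sigma}\sigma_{l}e^{i\sigma_{l}\xi_{l}}$ and the formula for the characteristic function of a Gaussian we get
\begin{equation}
\label{eq:cS}
c_{S}=(-i)^{j}e^{-j/2}\,\E_{\sigma}\Big(e^{-T(\sigma)}\prod_{l\in S}\sigma_{l}\Big),
\qquad
T(\sigma):=\sum_{\substack{l,l'\in[M]\\ l,\,M+l'\in S}}H_{ll'}\sigma_{l}\sigma_{M+l'}.
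\end{equation}
In particular $c_{\Set{l,M+l'}}=e^{-1}\sinh H_{ll'}$, so
\[
\int\forr(z)\,\nu=\frac{1}{eM}\sum_{l,l'}H_{ll'}\sinh H_{ll'}\geq\frac1e.
\]
Since $\forr\leq 1$, the set $\Set{f=1}$ has $\nu$-measure at least $(1/e-1/5)/(4/5)>1/5$.
Under the uniform measure $\int\forr(z)^{2}=1/M$, so the complement of $\Set{f=0}$ has measure at most $100/M<1/100$.
This proves \eqref{it:mass}.

Next, expand $e^{-T}$ in \eqref{eq:cS} into a power series.
The power $T^{q}$ has degree at most $2q$ in $\sigma$, so it contributes nothing if $2q<j$.
Moreover, $\abs{T}\leq j^{2}/(4\sqrt{M})=j^{2}/(8p^{3})$, and $q!\geq(j/2e)^{q}$ for $q\geq j/2$.
For $1\leq j\leq p$ it follows that
\begin{equation}
\label{eq:decay}
\abs{c_{S}}\leq e^{-1/2}\sum_{q\geq j/2}\Big(\frac{ej}{4p^{3}}\Big)^{q}\leq e^{-1/2}\sum_{q\geq j/2}p^{-2q}\leq p^{-j}.
\end{equation}
The bound $\abs{c_{S}}\leq p^{-\abs{S}}$ also holds for $S=\emptyset$.
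Define
\[
\psi:=\sum_{\abs{S}\leq p}c_{S}z_{S},
\qquad
\psi':=\sum_{\abs{S}>p}c_{S}z_{S}.
\]
Counting terms gives $\norm{\psi}_{\infty}\leq(m+1)^{p}$ and $\norm{\psi'}_{\infty}\leq 2^{m}$, as required.

\emph{The box norms.}
Identify a set $W\subset[p]^{2}$ with a matrix over $\F_{2}$, and put $\delta=2^{-r}=m^{-8}$.
For independent uniform $a^{(i)},b^{(j)}\in A$ we have
\begin{equation}
\label{eq:rank}
\E\prod_{(i,j)\in W}z_{l}(a^{(i)},b^{(j)})
=
\begin{cases}
\delta^{\rank W}&\text{if every row of $W$ has even weight,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, the bits $a_{l,0}^{(i)}$ produce the parity condition, and each of the other $r$ coordinates contributes the probability $2^{-\rank W}$ that a uniform vector lies in the kernel of $W$.
Different $l$ involve independent variables.

Taking $W=[2]^{2}$ gives $\norm{z_{S}}_{\square(2)}=\delta^{\abs{S}/4}=m^{-2\abs{S}}$.
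By the triangle inequality,
\[
\norm{\psi'}_{\square(2)}\leq\sum_{j>p}m^{j}m^{-2j}\leq 2^{-p},
\]
which proves \eqref{it:high}.

Expanding $\norm{\psi}_{\square(p)}^{p^{2}}$ gives a sum over families $(S_{ij})_{i,j\in[p]}$ with $\abs{S_{ij}}\leq p$.
Such a family is determined by the sets $W_{l}=\Set{(i,j):l\in S_{ij}}$, and $\sum_{l}\abs{W_{l}}=\sum_{i,j}\abs{S_{ij}}$.
We apply \eqref{eq:decay} and \eqref{eq:rank}, and then drop the restriction on the sizes of the $S_{ij}$, to obtain
\[
\norm{\psi}_{\square(p)}^{p^{2}}\leq\Big(\sum_{W\subset[p]^{2}}p^{-\abs{W}}\delta^{\rank W}\Big)^{m}.
\]
To specify a matrix of rank $\kappa$, choose $\kappa$ positions for rows that form a basis of the row space.
Give a row $\rho$ the weight $p^{-\abs{\rho}}$.
The choices for each basis row have total weight at most $(1+1/p)^{p}\leq e$.
The span of the basis rows projects injectively onto some $\kappa$ coordinates, so the choices for each remaining row have total weight at most $(1+1/p)^{\kappa}$.
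There are at most $p$ remaining rows.
Hence
\[
\sum_{W}p^{-\abs{W}}\delta^{\rank W}\leq\sum_{\kappa=0}^{p}\binom{p}{\kappa}e^{2\kappa}\delta^{\kappa}=(1+e^{2}\delta)^{p}.
\]
Thus $\norm{\psi}_{\square(p)}^{p^{2}}\leq\exp(e^{2}pm^{-7})\leq 2$, which proves \eqref{it:low}.
\end{proof}

The second problem is a function field analogue of the integer inner product from \cite{CLV}, whose factorization norm is shown to be large in \cite{CHHS}.
Rational places take over the role of small primes.

\begin{proof}[Proof of Proposition~\ref{prop:code}]
Let $V$ be as in Lemma~\ref{lem:code} and identify $A$ with $V^{32}$.
For $a,b\in A$ put
\[
P(a,b):=\sum_{j=1}^{32}a_{j}*b_{j}\in\F_{64}^{7d},
\]
and let $f$ be the indicator function of $\Set{P=0}$.

The players choose two independent uniform coordinates in $[7d]$.
The player who knows $a$ announces these coordinates of $a_{1},\dotsc,a_{32}$, which takes $384$ bits.
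The other player announces whether $P$ vanishes at both.
If $P=0$ the answer is correct, and otherwise it is wrong with probability at most $(4/7)^{2}<1/3$.
Hence $R(f)\leq 385$.

Since the characteristic is $2$, we have $P=0$ exactly when the sum of the first $16$ terms equals the sum of the last $16$ terms.
These two sums are independent and identically distributed in a set of size $64^{7d}$.
So they coincide with probability at least $2^{-42d}$.

Finally, choose a set $I$ of $d$ coordinates such that the projection $V\to\F_{64}^{I}$ is bijective.
Then
\[
L(a,b):=\Tr_{\F_{64}/\F_{2}}\sum_{l\in I}P(a,b)_{l}
\]
is a non-degenerate $\F_{2}$-bilinear form on $A$, and it vanishes wherever $P$ does.
The function $\chi:=(-1)^{L}$ therefore equals $1$ on $f^{-1}(1)$, and
\[
\norm{\chi}_{\square(2)}^{4}=\E(-1)^{L(a-a',b-b')}=\abs{A}^{-1}=2^{-192d}.\qedhere
\]
\end{proof}

\begin{thebibliography}{BDPW10}
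\bibitem[Aar10]{Aar} S. Aaronson, \emph{BQP and the polynomial hierarchy}, STOC 2010.
\bibitem[AA18]{AA} S. Aaronson and A. Ambainis, \emph{Forrelation: a problem that optimally separates quantum from classical computing}, SIAM J. Comput. 47 (2018).
\bibitem[Aus15]{Aus} T. Austin, \emph{Quantitative equidistribution for certain quadruples in quasi-random groups}, Combin. Probab. Comput. 24 (2015).
\bibitem[BNS92]{BNS} L. Babai, N. Nisan, and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. 45 (1992).
\bibitem[BDPW10]{BDPW} P. Beame, M. David, T. Pitassi, and P. Woelfel, \emph{Separating deterministic from randomized multiparty communication complexity}, Theory Comput. 6 (2010).
\bibitem[BCW98]{BCW} H. Buhrman, R. Cleve, and A. Wigderson, \emph{Quantum vs.\ classical communication and computation}, STOC 1998.
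\bibitem[CFL83]{CFL} A. K. Chandra, M. L. Furst, and R. J. Lipton, \emph{Multi-party protocols}, STOC 1983.
\bibitem[CLV19]{CLV} A. Chattopadhyay, S. Lovett, and M. Vinyals, \emph{Equality alone does not simulate randomness}, CCC 2019.
\bibitem[CHHS23]{CHHS} T.-M. Cheung, H. Hatami, K. Hosseini, and M. Shirley, \emph{Separation of the factorization norm and randomized communication complexity}, CCC 2023.
\bibitem[CT93]{CT} F. R. K. Chung and P. Tetali, \emph{Communication complexity and quasi randomness}, SIAM J. Discrete Math. 6 (1993).
\bibitem[GS96]{GS} A. Garcia and H. Stichtenoth, \emph{On the asymptotic behaviour of some towers of function fields over finite fields}, J. Number Theory 61 (1996).
\bibitem[GP08]{GP} D. Gavinsky and P. Pudl\'ak, \emph{Exponential separation of quantum and classical non-interactive multi-party communication complexity}, CCC 2008.
\bibitem[GRT22]{GRT} U. Girish, R. Raz, and A. Tal, \emph{Quantum versus randomized communication complexity, with efficient players}, Comput. Complexity 31 (2022).
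\bibitem[Gow08]{Gow} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).
\bibitem[GV19]{GV} W. T. Gowers and E. Viola, \emph{Interleaved group products}, SIAM J. Comput. 48 (2019).
\bibitem[Hat10]{Hat} H. Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. 175 (2010).
\bibitem[KLM24]{KLM} Z. Kelley, S. Lovett, and R. Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, STOC 2024.
\bibitem[KL25]{KL} Z. Kelley and X. Lyu, \emph{More efficient sifting for grid norms, and applications to multiparty communication complexity}, preprint, 2025.
\bibitem[LSS09]{LSS} T. Lee, G. Schechtman, and A. Shraibman, \emph{Lower bounds on quantum multiparty communication complexity}, CCC 2009.
\bibitem[Raz99]{Raz} R. Raz, \emph{Exponential separation of quantum and classical communication complexity}, STOC 1999.
\bibitem[RT22]{RT} R. Raz and A. Tal, \emph{Oracle separation of BQP and PH}, J. ACM 69 (2022).
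\bibitem[She11]{She} A. A. Sherstov, \emph{The pattern matrix method}, SIAM J. Comput. 40 (2011).
\bibitem[Shu+01]{Shum} K. W. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, and V. Deolalikar, \emph{A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound}, IEEE Trans. Inform. Theory 47 (2001).
\bibitem[YZ25]{YZ} G. Yang and J. Zhang, \emph{Quantum versus classical separation in simultaneous number-on-forehead communication}, preprint, 2025.
\bibitem[Zor15]{ZK} P. Zorin-Kranich, \emph{Corners over quasirandom groups}, arXiv preprint, July 2015.
\end{thebibliography}
\end{document}
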